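\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{On the Jancovici-Lebowitz-Manificat law\\ for the one-component plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate, uniformly in the volume, the probability that a large ball in the classical one-component plasma carries an abnormal charge. For charges much larger than the surface area we obtain the exact logarithmic asymptotics predicted by Jancovici, Lebowitz and Manificat, at every temperature and in every dimension $d\ge2$. For $d\ge3$ and high temperature we also treat smaller charges, and so establish all three regimes of their law.
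\end{abstract}

\section{Introduction}

This paper concerns large fluctuations of the electric charge in the classical one-component plasma. The model, also called jellium or the Coulomb gas, describes identical point charges in a uniform background of the opposite sign. Let $d\ge2$ and let $\T=\mathbb{R}^d/L\mathbb{Z}^d$, where $N=L^d$ is an integer. The Coulomb kernel $g$ solves
\begin{equation}
-\Delta g=\delta_0-\frac1N,\qquad \int_\T g=0 .
\end{equation}
The equilibrium law of $Z=(x_1,\dots,x_N)\in\T^N$ at inverse temperature $\beta>0$ is
\begin{equation}
\PP(dZ)\propto e^{-\beta H(Z)}dZ,\qquad H(Z)=\sum_{i<j}g(x_i-x_j).
\end{equation}
The density equals one, and the net charge in the ball $B_R$ is
\[
Q=\#\{i:x_i\in B_R\}-|B_R| .
\]

Because of screening, the variance of $Q$ is expected to grow like the surface area \cite{MY}. In 1993, Jancovici, Lebowitz and Manificat (JLM) \cite{JLM} argued that larger charges are produced by an electrical double layer along $\partial B_R$. Their prediction, made for $d=2,3$, is that $\PP(Q\ge R^\alpha)=\exp(-R^{\varphi(\alpha)+o(1)})$ with
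\begin{equation}\label{JLM}
\varphi(\alpha)=\begin{cases}
2\alpha-(d-1), & \frac{d-1}2<\alpha\le d-1,\\
3\alpha-2(d-1), & d-1\le\alpha\le d,\\
2\alpha-(d-2), & \alpha\ge d.
\end{cases}
\end{equation}
For $\alpha>d-1$ they also predicted the constant: the cost should be $\beta$ times the electrostatic energy of the layer.

The law is known for the Ginibre ensemble ($d=2$ and $\beta=4\pi$ in our units), where $Q$ is a sum of independent variables; see \cite{JLM,Sh,FL}. Its analogues were proved for zeros of the Gaussian entire function by Nazarov, Sodin and Volberg \cite{NSV}, and for the planar hierarchical Coulomb gas by Nishry and Yakir \cite{NY}.

For the true Coulomb gas at general temperature the results are partial, and they are mostly stated with a confining potential. Large deviation principles such as \cite{CGZ} apply when the ball is as large as the system. The local laws of Armstrong and Serfaty \cite{AS} give an upper bound of the predicted order for charges larger than $CR^{d-2/3}$. Thoma \cite{T1} proved the upper bound in the high-density regime of \eqref{JLM}, together with further discrepancy estimates. Lebl\'e \cite{L} proved that the planar gas is hyperuniform, with a logarithmic gain over the Poisson variance; see \cite{LR} for a recent account and \cite{BL} for the planar fluid phase. Debye screening at weak coupling was obtained in \cite{BF,I} by cluster expansions, for grand canonical states with conducting walls.

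We know of no earlier proof of the full law \eqref{JLM} for a three-dimensional Coulomb gas at any temperature, nor of its middle regime in the plane for general $\beta$. Our purpose is to prove the last two regimes, with the predicted constant, for all $\beta>0$ and $d\ge2$, and the remaining regime for $d\ge3$ and small $\beta$.

A related idea appears in kinetic theory. Hwang and Jang \cite{HJ} proved exponential relaxation for the Vlasov-Poisson-Fokker-Planck system in the whole space, although collisions do not damp the density fluctuation $\sigma$. They insert the Poisson equation into a macroscopic balance law. This produces the terms $\|\sigma\|^2$ and $\|\nabla\phi\|^2$, which have a good sign and contain no derivative of $\sigma$, so the size of the domain never enters. Our dissipation estimate at high temperature is a particle analogue of theirs.

Section \ref{s2} contains the statements, Section \ref{s3} the volume-independent estimates, and Sections \ref{s4} and \ref{s5} the proofs of the theorems.

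\section{Notations and Main Results}\label{s2}

A finite configuration $X$ is identified with its counting measure. It has $|X|$ points, and $X\pm x$ denotes $X$ with the point $x$ added or removed. For $x\in\T$, $|x|$ is the distance to the origin. The norm of $L^2(\T)$ is $\|\cdot\|$, and $\hat f(\xi)=\int_\T fe^{-i\xi\cdot x}dx$. Positive constants $c,C$ may depend on $d$ and $\beta$, and $c_d,C_d$ only on $d$. None depends on $L$ or $R$.

Since $g$ is a rescaling of the kernel of the unit torus,
\begin{equation}\label{gb}
|\nabla^jg(x)|\le C_d|x|^{2-d-j}\ \ (j=1,2),\qquad -C_dL^{2-d}\le g(x)\le C_d|x|^{2-d}\ \ \text{if }d\ge3 .
\end{equation}
Fix a smooth radial probability density $\eta$ supported in $B_1$. For $1\le\ell\le L/10$ put
\[
\eta_\ell=\ell^{-d}\eta(\cdot/\ell),\qquad \omega_\ell=(1-\ell^2\Delta)^{-1}\eta_\ell,\qquad \omega=\omega_1,\qquad \bar f=\eta*f .
\]
The function $\omega_\ell$ is a probability density on $\T$. It satisfies $\omega_\ell\le C_d\ell^{-d}$ everywhere, and $\omega_\ell\ge c_d\ell^{-d}$ on $B_{6\ell}$ because it is the periodization of its positive whole-space version. By Newton's theorem there is $\Gamma_\ell\ge0$, supported in $B_\ell$, with
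\begin{equation}\label{newton}
-\Delta\Gamma_\ell=\delta_0-\eta_\ell,\qquad \int\Gamma_\ell=C_d\ell^2,\qquad g-\eta_\ell*g=\Gamma_\ell-\frac1N\int\Gamma_\ell .
\end{equation}

Write $V_0=|B_R|$, and let $A(V)$ be the surface area of a ball of volume $V$. For $q\ge-V_0$ let $R_q$ be the radius of a ball of volume $V_0+q$, and set
\[
p_R(q)=\PP(Q\ge q)\ \text{ if }q>0,\qquad p_R(q)=\PP(Q\le q)\ \text{ if }q<0 .
\]

\begin{definition}[Energy of the double layer]
Let $\psi_q(V)=V_0+q-V$ for $V$ between $V_0$ and $V_0+q$, and $\psi_q(V)=0$ otherwise. We define
\[
\langle\psi,\psi'\rangle=\int_0^\infty\frac{\psi(V)\psi'(V)}{A(V)^2}\,dV,\qquad I_R(q)=\frac12\langle\psi_q,\psi_q\rangle .
\]
\end{definition}

\begin{remark}
This is the field energy created when the shell between the radii $R$ and $R_q$ is emptied and its charge is placed on $\partial B_R$. Direct integration gives
\[
I_R(q)\sim\frac{|q|^3}{6|\partial B_R|^2}\quad\text{for }|q|\ll R^d .
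\]
For $q\gg R^d$, $I_R(q)$ is asymptotic to $q^2R^{2-d}/(2(d-2)|\partial B_1|)$ if $d\ge3$, and to $q^2\log(q/R^2)/(8\pi)$ if $d=2$.
\end{remark}

Our first theorem covers every charge that is large compared with the surface area. The case $q=-V_0$ is the probability that the ball is empty.

\begin{theorem}\label{thm1}
Let $d\ge2$, $\beta>0$ and $\varepsilon>0$. There is $K$ such that
\[
\big|\log p_R(q)+\beta I_R(q)\big|\le\varepsilon\,\beta I_R(q)
\]
whenever $R\ge K$, $q\ge-V_0$, $|q|\ge KR^{d-1}$ and $L\ge10\max\{R,R_q\}$.
\end{theorem}

The second theorem deals with smaller charges through the Laplace transform.

\begin{theorem}\label{thm2}
For $d\ge3$ there is $\beta_0(d)>0$ such that, for $0<\beta\le\beta_0$, $R\ge4$, $L\ge10R$ and $|t|\le1$,
\begin{equation}\label{mgf}
c\,t^2R^{d-1}\le\log\E e^{tQ}\le C(1+t^2R^{d-1}).
\end{equation}
The lower bound holds for all $d\ge2$ and $\beta>0$.
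\end{theorem}

Together they give the whole of \eqref{JLM}, with no $o(1)$ in the exponent.

\begin{theorem}[JLM law]\label{thm3}
Let $d\ge3$ and $0<\beta\le\beta_0$. If $R\ge C$, $q\ge-V_0$, $|q|\ge CR^{(d-1)/2}$ and $L\ge20\max\{R,R_q\}$, then
\[
e^{-CJ}\le p_R(q)\le e^{-cJ},\qquad
J=\begin{cases}
q^2/R^{d-1}, & |q|\le R^{d-1},\\
|q|^3/R^{2d-2}, & R^{d-1}\le|q|\le R^d,\\
q^2/R^{d-2}, & |q|\ge R^d.
\end{cases}
\]
\end{theorem}

The deduction is short, so we give it now. Take $K$ from Theorem \ref{thm1} with $\varepsilon=1/2$. For $|q|\ge KR^{d-1}$ the claim follows from that theorem, since $I_R(q)$ is comparable to $J$. For $|q|\le c_1R^{d-1}$ with $c_1$ small, the upper bound follows from \eqref{mgf} and Markov's inequality. For the lower bound take $t=2q/(cR^{d-1})$, with $c$ from \eqref{mgf}. The Paley-Zygmund inequality gives
\[
\PP\Big(e^{tQ}\ge\tfrac12\E e^{tQ}\Big)\ge\frac{(\E e^{tQ})^2}{4\,\E e^{2tQ}}\ge e^{-CJ},
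\]
and on this event $tQ\ge2tq-\log2\ge tq$. In the remaining range $c_1\le|q|/R^{d-1}\le K$ we use the monotonicity of $p_R$ and the bounds at the two endpoints.

In the plane, the estimates behind Theorem \ref{thm1} also identify the size of typical fluctuations.

\begin{corollary}\label{cor}
If $d=2$ and $\beta>0$, then $cR\le\Var Q\le CR$ for $R\ge C$ and $L\ge10R$.
\end{corollary}

\begin{remark}
The bounds on $p_R(q)$ are uniform in $L$. They therefore hold for every infinite-volume limit point of $\PP$.
\end{remark}

\begin{remark}
In the first regime of \eqref{JLM} we determine the order of $\log p_R(q)$ but not the constant. We do not prove that regime for $d=2$, or at low temperature.
\end{remark}

Theorem \ref{thm1} rests on a bound for the electric potential in an arbitrary positive background (Proposition \ref{prop2}). Theorem \ref{thm2} rests on a dissipation inequality containing the same two macroscopic terms as in \cite{HJ} (Proposition \ref{prop3}). Several other ingredients are borrowed. Subsection \ref{ss1} is a version of Thoma's isotropic averaging \cite{T1,T2}. The identity \eqref{bochner} is from \cite{KL,BCDP}, and its combination with positive definiteness of the Mayer function is due to Kondratiev, Kuna and Ohlerich \cite{KKO}; see also \cite{G}. The Coulomb Mayer function is not positive definite, and we absorb the defect with a Hardy-type inequality. Turning a linear statistic into a change of background is standard, as in \cite{S}. The lower bound in \eqref{mgf} is a finite version of Mermin's argument \cite{M}.

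\section{Screening estimates}\label{s3}

This section has three parts. We first bound the local density, then the potential, and finally the dissipation of an auxiliary dynamics at high temperature.

\subsection{Local density estimates}\label{ss1}

We begin with a mean value inequality.

\begin{lemma}\label{lem}
Let $\Phi$ be the potential of finitely many point charges and a bounded density, and suppose that $\Delta\Phi\le b-X$ for a constant $b\ge0$ and a configuration $X$. Then
\[
\Phi\ge\eta_\ell*\Phi-C_db\ell^2,\qquad \Phi\ge\omega_\ell*\Phi+\ell^2\omega_\ell*X-C_db\ell^2 .
\]
\end{lemma}

\begin{proof}
We have $\Phi-\eta_\ell*\Phi=\Gamma_\ell*(-\Delta\Phi)$ and $\eta_\ell*\Phi-\omega_\ell*\Phi=\ell^2\omega_\ell*(-\Delta\Phi)$. Both kernels are nonnegative.
\end{proof}

The lemma will always be paired with the following consequence of $se^{-\tau s}\le1/\tau$, valid for $\tau>0$:
\begin{equation}\label{elem}
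\sum_{y\in X}\omega_\ell(x-y)\,e^{-\tau\,\omega_\ell*(X-y)(x)}\le\tau^{-1}e^{\tau\|\omega_\ell\|_\infty}.
\end{equation}

A \emph{background} is a measurable function $m$ with $0\le m\le b$ and $\int m=N$; in particular $b\ge1$. Put
\[
\PP_m(dZ)\propto e^{\beta\sum_i(g*m)(x_i)}\PP(dZ),\qquad \Phi_X=g*(X-m),\qquad \Phi=\Phi_Z .
\]
For $m=1$ this is $\PP$. The Poisson equation reads
\begin{equation}\label{poisson}
-\Delta\Phi=Z-m,
\end{equation}
and $\Delta\Phi_X\le b-X$ whenever $|X|\le N$. Let $X=Z-x_1$ and
\[
r(x,X)=Ne^{-\beta\Phi_X(x)}\Big/\int e^{-\beta\Phi_X}.
\]
Since $r/N$ is the conditional density of $x_1$ given $X$, we have the balance identity
\begin{equation}\label{bal}
\E_m\sum_if(x_i,Z-x_i)=\E_m\int r(x,X)f(x,X)\,dx\qquad(f\ge0).
\end{equation}

\begin{proposition}\label{prop1}
For every $x\in\T$,
\begin{equation}\label{dens}
\E_m\,r(x,X)\le e^{Cb},\qquad \E_me^{c_d\beta Z(B_3(x))}\le e^{Cb}.
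\end{equation}
Moreover, the pair correlation function $\rho_2(x-y)$ of $\PP$ is bounded by $C$.
\end{proposition}

\begin{proof}
Write $S=\omega*X(x)$. Lemma \ref{lem} and Jensen's inequality give
\[
r(x,X)\le e^{Cb-\beta S}\int\omega(x-y)\,r(y,X)\,dy .
\]
Multiply by $e^{\beta S/2}$ and use \eqref{bal}, then \eqref{elem} with $\tau=\beta/2$. The result is
\[
\E_m\big[r(x,X)\,e^{\beta\,\omega*X(x)/2}\big]\le e^{Cb},
\]
which contains the first bound. If $B_3(x)$ holds $n$ particles, each of them satisfies $\omega*(Z-x_i)(x_i)\ge c_d(n-1)$. Integrating the last display over $B_3(x)$ and using \eqref{bal} gives the second bound.

Finally, take $m=1$ and condition on $x_N$. The fixed charge only decreases the Laplacian of the potential, so the same argument bounds the density of the other particles. This conditional density is $\rho_2$.
\end{proof}

\subsection{Macroscopic equation for the potential}

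We now show that a positive background keeps the potential nearly constant, at every temperature. As in \cite{HJ}, the Poisson equation supplies a term of order zero, which replaces a Poincar\'e inequality for the torus.

\begin{proposition}\label{prop2}
There is $\theta=\theta(d,\beta)>0$ with the following property. If $0<\delta\le m\le b$ and $L\ge L_0(d,\delta)$, then for all $x,y\in\T$
\begin{equation}\label{pot}
\log\E_me^{\theta|\bar\Phi(x)-\bar\Phi(y)|}\le C_\delta\big(b+\log(2+|x-y|)\big),
\end{equation}
where $C_\delta$ depends only on $d,\beta,\delta$.
\end{proposition}

\begin{proof}
In this proof $C$ may depend on $\delta$. Fix $y$, choose $\ell=\ell(\delta)\ge1$ with $\eta_\ell\le\delta/2$, and put
\[
\gamma(x)=\eta_\ell*g(0)-\eta_\ell*g(x-y),\qquad \Psi(x)=\bar\Phi(x)-\bar\Phi(y)-\gamma(x).
\]
By \eqref{gb} and \eqref{newton},
\begin{equation}\label{gamma}
|\gamma(x)|\le C\log(2+|x-y|),\qquad |\gamma(x)-\bar g(0)+\bar g(x-y)|\le C,\qquad -1\le\Delta\gamma\le\delta/2 .
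\end{equation}
The function $M(x)=\E_me^{\theta\Psi(x)}$ is smooth on $\T$. It suffices to show that its maximum $M_*$ is at most $e^{Cb}$, because $x$ and $y$ can then be exchanged.

\emph{The term of order zero.} By \eqref{poisson}, $\Delta\Psi\ge\delta/2-\bar Z$. Hence
\[
-\Delta M+\frac{\theta\delta}2M\le\theta\,\E_m\big[\bar Ze^{\theta\Psi}\big].
\]
From now on $x$ is a maximum point of $M$. There
\begin{equation}\label{zero}
\frac\delta2M_*\le\E_m\big[\bar Z(x)e^{\theta\Psi(x)}\big].
\end{equation}

\emph{The potential at the particles.} Since $r(x',X)e^{\beta(\Phi_X(x')-\Phi_X(z))}=r(z,X)$, identity \eqref{bal} gives
\[
\E_m\sum_i\eta(x-x_i)\int\eta(y-z)e^{\beta(\Phi_{Z-x_i}(x_i)-\Phi_{Z-x_i}(z))}dz=\E_m\int\eta(y-z)r(z,X)\,dz\le e^{Cb}.
\]
Apply Jensen's inequality in $z$. By Lemma \ref{lem} and \eqref{gamma},
\[
\Phi_{Z-x_i}(x_i)-\bar\Phi_{Z-x_i}(y)\ge\bar\Phi(x_i)-\bar g(0)-\bar\Phi(y)+\bar g(x_i-y)-Cb\ge\Psi(x_i)-Cb .
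\]
Together with \eqref{dens}, this yields
\begin{equation}\label{Tb}
\E_mT\le e^{Cb},\qquad T:=\sum_i\eta(x-x_i)\big(1+e^{\beta\Psi(x_i)}\big).
\end{equation}

\emph{From the particles to the point $x$.} Let $n=Z(B_3(x))$. On $B_2(x)$ we have $|\Delta\Psi|\le C_d(n+b)$. So $\Psi$ differs there by at most $C_d(n+b)$ from the harmonic function with the same boundary values. For $x'\in B_1(x)$, the harmonic measure of $\partial B_2(x)$ seen from $x'$ is at most $1/\lambda$ times the uniform measure, for some $\lambda=\lambda(d)\in(0,\frac12]$. Subtracting $\lambda$ times the former from the latter, we find
\[
\Psi(x)\le\lambda\Psi(x')+(1-\lambda)\int\Psi\,d\mu+C_d(n+b),
\]
where $\mu$ is a probability measure on $\partial B_2(x)$ bounded by twice the uniform one. Let $W$ be the uniform average of $e^{\theta\Psi}$ over $\partial B_2(x)$. Then $\E_mW\le M_*$, and $e^{\theta\int\Psi d\mu}\le2W$.

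Suppose $\theta\le\beta/2$, so that $e^{\lambda\theta\Psi}\le(1+e^{\beta\Psi})^{\lambda/2}$. Take $x'=x_i$, exponentiate, and sum with the weights $\eta(x-x_i)$. By concavity,
\[
\bar Z(x)e^{\theta\Psi(x)}\le e^{Cb}\,(1+n)e^{C_d\theta n}\;T^{\lambda/2}\;W^{1-\lambda}.
\]
We use H\"older's inequality with exponents $2/\lambda$, $2/\lambda$ and $1/(1-\lambda)$. If $\theta/\beta$ is below a dimensional constant, \eqref{dens} controls the factor containing $n$. With \eqref{zero} and \eqref{Tb} we obtain $M_*\le e^{Cb}M_*^{1-\lambda}$. Since $M_*$ is finite, $M_*\le e^{Cb/\lambda}$.
\end{proof}

We record the form in which \eqref{pot} is used. Let $f$ be bounded and radial, with $\int f=0$, and supported in $\{||x|-R|\le h\}\cap B_{L/2}$. Then $\int f(x)\bar\Phi(Rx/|x|)\,dx=0$. Subtracting this term and using Jensen's inequality in \eqref{pot}, we get
\begin{equation}\label{radial}
\E_m\Big|\int f\bar\Phi\Big|\le C_\delta\|f\|_{L^1}\big(b+\log(2+h)\big).
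\end{equation}

\subsection{Dissipation at high temperature}

Here $d\ge3$, $\beta\le1$, $|t|\le1$ and $B=B_R$. We let the number of particles fluctuate slightly. Let $\tP_t$ be the law on configurations with at most $2N$ points whose density with respect to $\sum_ndx_1\cdots dx_n/n!$ is proportional to
\[
w_t(X)=\exp\Big(tX(B)-\beta H(X)-\tfrac12(|X|-N)^2\Big).
\]
In this subsection $r(x,X)=w_t(X+x)/w_t(X)$ if $|X|<2N$, and $r=0$ if $|X|=2N$. The product $r(x,X)r(y,X+x)$ is symmetric in $x,y$, and the balance identity becomes
\begin{equation}\label{gnz}
\tE_t\sum_{x\in X}f(x,X-x)=\tE_t\int r(x,X)f(x,X)\,dx .
\end{equation}
With $D_xG(X)=G(X+x)-G(X)$, consider the birth and death generator
\[
\LL G(X)=\int r(x,X)D_xG(X)\,dx-\sum_{x\in X}D_xG(X-x).
\]
For fixed $L$ its rates are bounded. By \eqref{gnz} it is a bounded self-adjoint operator on $L^2(\tP_t)$, with
\begin{equation}\label{form}
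-\tE_t[F\LL G]=\tE_t\int r\,D_xF\,D_xG\,dx .
\end{equation}
To a function $G$ we associate a density fluctuation and its potential,
\[
\sigma(x)=r(x,X)D_xG(X),\qquad \phi=g*\sigma .
\]
Let $\one_*$ be the indicator of $\{|X|\le2N-2\}$.

\begin{proposition}\label{prop3}
We have $\tE_t\,r(x,X)\le C_d/\beta$. If $\beta\le\beta_0(d)$, then every $G\in L^2(\tP_t)$ satisfies
\begin{equation}\label{diss}
\tE_t(\LL G)^2\ge\frac12\tE_t\int r(D_xG)^2dx+\tE_t\,\one_*\Big[\frac\beta6\|\nabla\phi\|^2+\frac14\Big(\int\sigma\Big)^2\Big].
\end{equation}
\end{proposition}

\begin{proof}
\emph{The Bochner identity.} From the definition of $\LL$,
\[
\begin{split}
-D_x\LL G={}&D_xG+\int\big(r(y,X)-r(y,X+x)\big)D_yG\,dy\\
&-\int r(y,X+x)D_yD_xG\,dy+\sum_{y\in X}D_yD_xG(X-y).
\end{split}
\]
Multiply by $\sigma(x)$ and integrate. On the left we use \eqref{form}, and on the last term \eqref{gnz}. This gives
\begin{equation}\label{bochner}
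\tE_t(\LL G)^2=\mathcal{A}_1+\mathcal{A}_2+\tE_t\iint\sigma(x)\mathcal{K}(x-y)\sigma(y)\,dx\,dy,
\end{equation}
where
\[
\mathcal{A}_1=\tE_t\int r(D_xG)^2dx,\qquad \mathcal{A}_2=\tE_t\iint r(x,X)r(y,X+x)(D_yD_xG)^2dx\,dy .
\]
If $|X|\le2N-2$, then $\mathcal{K}=1-e^{-1}Y$ with $Y=e^{-\beta g}$. If $|X|=2N-1$, then $\mathcal{K}=1$ and the double integral is nonnegative.

\emph{The Poisson equation.} The function $Y$ is smooth and vanishes to infinite order at the origin. The equation for $g$ therefore gives
\[
\Delta Y=\nu-\frac\beta NY,\qquad \nu:=\beta^2|\nabla g|^2Y\ge0 .
\]
By Jensen's inequality and \eqref{gb}, $\int Y\ge N$ and $Y\le2$ for small $\beta$. Thus $\beta\le\int\nu\le2\beta$ and $\hat{\mathcal K}(0)\ge N/4$. For a nonzero frequency $\xi$,
\[
\hat{\mathcal K}(\xi)=\frac{\hat\nu(\xi)}{e(|\xi|^2-\beta/N)},\qquad \frac{|\xi|^2}2\le|\xi|^2-\frac\beta N\le|\xi|^2 .
\]
Let $a=C_d\beta^{1/(d-2)}$, with $C_d$ so large that \eqref{gb} gives $\int_{|x|>a}\nu\le\beta/8$. If $|\xi|\le1/(2a)$, then $\cos(\xi\cdot x)\ge7/8$ on $B_a$, so $\hat\nu(\xi)\ge\beta/2$. For the other frequencies we use $\hat\nu\ge-2\beta$. In both cases $\hat{\mathcal K}(\xi)\ge\beta/(6|\xi|^2)-C_d\beta a^2$. Hence, for $|X|\le2N-2$,
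\begin{equation}\label{mayer}
\iint\sigma\mathcal{K}\sigma\ge\frac\beta6\|\nabla\phi\|^2+\frac14\Big(\int\sigma\Big)^2-C_d\beta^{\frac d{d-2}}\|\sigma\|^2 .
\end{equation}

\emph{A Hardy-type inequality.} The last term of \eqref{mayer} contains $r^2$, which has no bound uniform in $L$. Apply Lemma \ref{lem} to $g*X$ with $b=2$, and write $S(X)=\omega*X(x)$. Since $|t|\le1$,
\[
r(x,X)\le C_de^{-\beta S(X)}\int\omega(x-y)\,r(y,X)\,dy .
\]
By \eqref{gnz} and \eqref{elem}, this proves $\tE_t\,r\le C_d/\beta$. Adding the point $x$ to $X$ changes the $\omega$-average of $\log r(\cdot,X)$ at $x$ by $-1-\beta\,\omega*g(0)\ge-C_d$, provided $|X|\le2N-2$. So the same argument gives
\[
\one_*\,r(x,X)\le C_de^{-\beta S(X)}\int\omega(x-y)\,r(y,X+x)\,dy .
\]
Fix $x$ and put $u=D_xG$. Multiply the last inequality by $r(x,X)u(X)^2$, and use $u(X)^2\le2u(X+y)^2+2(D_yu)^2$. By symmetry, \eqref{gnz} and \eqref{elem}, the part with $u(X+y)$ contributes
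\[
C_d\,\tE_t\Big[r(x,X)u(X)^2\sum_{y\in X}\omega(x-y)e^{-\beta S(X-y)}\Big]\le\frac{C_d}\beta\,\tE_t\big[r(x,X)u^2\big].
\]
In the other part we bound $\omega$ by $C_d$. Integration in $x$ gives
\begin{equation}\label{hardy}
\tE_t\,\one_*\|\sigma\|^2\le C_d\big(\beta^{-1}\mathcal{A}_1+\mathcal{A}_2\big).
\end{equation}
Since $\beta^{d/(d-2)}\beta^{-1}\to0$ as $\beta\to0$, inequality \eqref{diss} follows from \eqref{bochner}, \eqref{mayer} and \eqref{hardy}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s4}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix a small $\delta\in(0,\frac14)$ and put
\[
h=|q|/R^{d-1},\qquad w=\delta\min\{|q|,V_0\},\qquad I=I_R(q).
\]
The symbol $o(1)$ refers to $\min\{h,R\}\to\infty$ with $\delta$ fixed, uniformly in $L$. From the definition of $I$,
\begin{equation}\label{Ilow}
I\ge c_d\,q^2A(V_0)^{-2}\min\{|q|,V_0\}\ge c_d|q|\,h\min\{h,R\}.
\end{equation}
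In particular,
\begin{equation}\label{thin}
\langle\psi,\psi\rangle\le C_d\delta I\quad\text{if }|\psi|\le2|q|\text{ and }\operatorname{supp}\psi\subset[V_0-2w,V_0+2w].
\end{equation}
We may assume that $w\ge|B_{R+1}|-|B_R|$.

\emph{Step 1: change of background.} Call a Lipschitz function $\psi$ on $[0,\infty)$ admissible if $\psi(0)=0$, $\psi(V)=0$ for $|V-V_0|\ge2|q|$, and
\[
-(1-\delta)\le\frac{d\psi}{dV}\le\frac{2|q|}w .
\]
Writing $V=|B_{|x|}|$, define
\[
m_0(x)=1+\frac{d\psi}{dV}(V),\qquad U_0(x)=\int_V^\infty\frac{\psi}{A^2},\qquad m=\bar m_0,\qquad U=\bar U_0 .
\]
The functions $U_0$ and $U$ are supported in $B_{L/2}$, and we regard them as functions on $\T$. They satisfy
\[
-\Delta U=m-1,\qquad \|\nabla U\|^2\le\|\nabla U_0\|^2=\langle\psi,\psi\rangle,\qquad \int U=\int_0^\infty\frac{V\psi}{A^2}\,dV .
\]
Moreover $\delta\le m\le b$ with $b\le C_\delta(1+h/R)$. The function $m_0-1$ is radial, has integral zero and $L^1$ norm at most $8|q|$, and is supported in $\{||x|-R|\le C_dh\}$.

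Let $F=\sum_iU(x_i)-\int U$. For $0\le\tau\le1$, the measure proportional to $e^{\beta\tau F}\PP$ is $\PP_{m_\tau}$, where $m_\tau=1+\tau(m-1)$ lies between $\delta$ and $b$. If $\Phi$ is the potential for this background, \eqref{poisson} gives
\[
F=\int U(m_\tau-1)+\int U\,d(Z-m_\tau)=\tau\|\nabla U\|^2+\int(m_0-1)\bar\Phi .
\]
By \eqref{radial} and \eqref{Ilow}, the last term has expectation at most
\[
C_\delta|q|\big(1+h/R+\log(2+h)\big)=o(1)I
\]
in absolute value. Since $\frac d{d\tau}\log\E e^{\beta\tau F}=\beta\,\E_{m_\tau}F$, we conclude that
\begin{equation}\label{gauss}
\log\E e^{\beta F}=\frac\beta2\|\nabla U\|^2+o(1)I,\qquad \Ent(\PP_m|\PP)=\frac\beta2\|\nabla U\|^2+o(1)I .
\end{equation}
Here $\Ent(\PP_m|\PP)=\beta\,\E_mF-\log\E e^{\beta F}$ is the relative entropy.

\emph{Step 2: upper bound.} Take
\[
\psi=(1-\delta)\chi\psi_q,\qquad \chi(V)=\min\{1,(|V-V_0|-w)_+/w\}.
\]
This function is admissible, because $\psi_q\,d\chi/dV\ge0$ for either sign of $q$. Let $a=U_0(0)=\int\psi A^{-2}$. If $q>0$, then $U\ge0$ everywhere and $U=a$ on $B_R$. If $q<0$, then $a\le U\le0$ everywhere and $U=0$ outside $B_R$. In both cases $\sum_iU(x_i)\ge a(V_0+q)$ on the event that defines $p_R(q)$. On that event,
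\[
F\ge\int_0^\infty\frac{\psi(V)(V_0+q-V)}{A(V)^2}\,dV=\langle\psi,\psi_q\rangle .
\]
Markov's inequality and \eqref{gauss} give
\[
\begin{split}
\log p_R(q)&\le-\beta\langle\psi,\psi_q\rangle+\frac\beta2\langle\psi,\psi\rangle+o(1)I\\
&=-\beta I+\frac\beta2\langle\psi_q-\psi,\psi_q-\psi\rangle+o(1)I .
\end{split}
\]
By \eqref{thin}, the right side is at most $-\beta(1-C_d\delta-o(1))I$. This is the upper bound, as $\delta$ is arbitrary.

\emph{Step 3: lower bound for $q\ge-(1-\kappa)V_0$.} Fix $\kappa\in(0,\frac12)$, take $\delta\le\kappa/8$, and let $q'=q(1+\delta)/(1-\delta)$. On the side of $V_0$ where $\psi_{q'}$ is supported, set $\psi=(1-\delta)\psi_{q'}$. On the other side let $\psi$ go linearly from $\psi(V_0)=(1+\delta)q$ to zero over an interval of length $w$. Then $\psi$ is admissible.

The substitution $V-V_0\mapsto(q'/q)(V-V_0)$ shows that $I_R(q')\le(1+C_\kappa\delta)I$. For $q<0$ this uses $V_0+q'\ge\kappa V_0/2$. By \eqref{thin} and \eqref{gauss},
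\[
\Ent(\PP_m|\PP)\le\beta\big(1+C_\kappa\delta+o(1)\big)I .
\]
Choose smooth radial functions $f_\pm$ with values in $[0,1]$, equal to $\one_{B_R}$ outside $\{||x|-R|\le3\}$, such that $|\Delta f_\pm|\le C_d$ and $\bar f_-\le\one_{B_R}\le\bar f_+$. Then
\[
\int\bar f_\pm\,d(Z-m)=-\int\bar\Phi\,\Delta f_\pm,\qquad \int\bar f_\pm m=V_0+\psi(V_0)+O(bR^{d-1}).
\]
So \eqref{radial} gives
\[
\E_m|Q-(1+\delta)q|\le C_\delta\,bR^{d-1}=o(1)|q| .
\]
The event $\mathcal{E}$ that defines $p_R(q)$ therefore has $\PP_m(\mathcal E)=1-o(1)$. The entropy inequality
\[
\PP_m(\mathcal E)\log\frac1{\PP(\mathcal E)}\le\Ent(\PP_m|\PP)+\log2
\]
now gives $-\log p_R(q)\le\beta(1+C_\kappa\delta+o(1))I$. Again $\delta$ is arbitrary.

\emph{Step 4: nearly empty balls.} For $t\ge0$ let $\PP^t\propto e^{-tZ(B_R)}\PP$. It satisfies \eqref{bal} with $r(x,X)\propto\exp(-t\one_{B_R}(x)-\beta\Phi_X(x))$. If $x\in B_R$, then $\omega_R*\one_{B_R}(x)\le1-c_d$. Lemma \ref{lem} with $\ell=R$ and Jensen's inequality give, for such $x$,
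\[
r(x,X)\le e^{CR^2-c_dt}\,e^{-\beta R^2\omega_R*X(x)}\int\omega_R(x-y)\,r(y,X)\,dy .
\]
By \eqref{bal} and \eqref{elem},
\[
-\frac d{dt}\log\E e^{-tZ(B_R)}=\E^tZ(B_R)\le CV_0\,e^{CR^2-c_dt}.
\]
Integrate from $t_0=CR^2/c_d$ to infinity. This yields
\[
\log p_R(-V_0)\ge\log\E e^{-t_0Z(B_R)}-CV_0\ge\log p_R\big(-(1-\kappa)V_0\big)-C\kappa R^{d+2}-CR^d,
\]
with $C$ independent of $\kappa$. If $-V_0\le q\le-(1-\kappa)V_0$, then $p_R(q)\ge p_R(-V_0)$ and $I\ge I_R(-(1-\kappa)V_0)\ge c_dR^{d+2}$. Step 3 thus gives $-\log p_R(q)\le\beta(1+C\kappa+o(1))I$ in this range. Choosing first $\kappa$, then $\delta$, then $K$ completes the proof.
\end{proof}

\section{Proofs of Theorem \ref{thm2} and Corollary \ref{cor}}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1: the number of particles under $\tP_t$.} Let $d\ge3$, $\beta\le\beta_0$, and let $\mathcal{Z}_n=\int_{\T^n}e^{-\beta H}$. We claim that
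\begin{equation}\label{ratio}
1\le\frac{\mathcal{Z}_{n+1}}{N\mathcal{Z}_n}\le C\qquad(0\le n<2N).
\end{equation}
The lower bound is Jensen's inequality in the last variable, since $\int g=0$. For the upper bound we use the usual smearing argument \cite{LN}. By \eqref{newton}, $g\ge\eta*\eta*g-C_d/N$. The kernel $\eta*\eta*g$ is positive definite and bounded by $C_d$. Hence $H(X)\ge-C_d|X|$ for $|X|\le2N$. In the Gibbs measure of $n+1$ particles, $N\mathcal{Z}_n/\mathcal{Z}_{n+1}$ is the expectation of $\exp(\beta\sum_{j\ge2}g(x_1-x_j))$. By symmetry the exponent has the same mean as $2\beta H/(n+1)$, so Jensen's inequality proves \eqref{ratio}.

The probabilities $\pi_n=\tP_0(|X|=n)$ satisfy
\[
\frac{\pi_{n+1}}{\pi_n}=e^{-(n-N)-1/2}\,\frac{\mathcal{Z}_{n+1}}{(n+1)\mathcal{Z}_n}.
\]
Thus $\pi_n\le Ce^{-(n-N)^2/4}\pi_N$, and consequently, for $|t|\le1$,
\begin{equation}\label{levels}
\pi_N\ge c,\qquad \big|\tE_0|X|-N\big|\le C,\qquad 2N\,\tP_t(|X|=2N)\le2Ne^{4N}\pi_{2N}\le C .
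\end{equation}

\emph{Step 2: upper bound.} By \eqref{form} and \eqref{diss}, the spectrum of $-\LL$ lies in $\{0\}\cup[\frac12,\infty)$. Its kernel consists of the constants. Let $F=X(B)$, and solve $-\LL G=F-\tE_tF$. The variance $\mathcal V$ of $F$ under $\tP_t$ then has two expressions:
\[
\mathcal V=\tE_t(\LL G)^2=\tE_t\int\one_B\,\sigma .
\]
Write $\one_B=f_1+f_2$ with $f_2=\eta*\one_B$, so that $\|f_1\|^2+\|\nabla f_2\|^2\le C_dR^{d-1}$. The Poisson equation for $\phi$ gives
\[
\Big|\int f_2\sigma\Big|\le\|\nabla f_2\|\,\|\nabla\phi\|+\Big|\int\sigma\Big| .
\]
By the Cauchy-Schwarz inequality, \eqref{gnz} and the bound on $\tE_t\,r$,
\[
\tE_t\int|f_1\sigma|\le C\|f_1\|\mathcal{A}_1^{1/2},\qquad \tE_t(1-\one_*)\int|\sigma|\le\big(2N\,\tP_t(|X|=2N)\big)^{1/2}\mathcal{A}_1^{1/2}.
\]
These three bounds, with \eqref{diss} and \eqref{levels}, give $\mathcal V\le CR^{(d-1)/2}\mathcal V^{1/2}$. Hence
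\[
\frac{d^2}{dt^2}\log\tE_0e^{tF}=\mathcal V\le CR^{d-1}\qquad(|t|\le1).
\]
By translation invariance and \eqref{levels}, $|\tE_0F-V_0|\le C$. Finally, $\PP$ is $\tP_0$ conditioned on $|X|=N$. Therefore
\[
\E e^{tQ}\le\pi_N^{-1}\,\tE_0e^{t(F-V_0)}\le e^{C(1+t^2R^{d-1})}.
\]

\emph{Step 3: lower bound.} Now $d\ge2$ and $\beta>0$ are arbitrary. Let $\zeta:\mathbb{R}\to[0,1]$ be smooth, supported in $(-2,2)$ and equal to one on $[-1,1]$. Put
\[
v(x)=\zeta(|x|-R)\frac x{|x|},\qquad \mathsf{T}x=x-sv(x),
\]
where $|s|\le c_d\le1$ is so small that $|s\nabla v|\le1/4$. Let $\PP'$ be the law of $\mathsf{T}Z=(\mathsf{T}x_1,\dots,\mathsf{T}x_N)$. Then $\E'Q=|B_{R+s}|-|B_R|$, and
\[
\Ent(\PP'|\PP)=-\int\log\det\nabla\mathsf{T}+\frac\beta2\iint\rho_2(x-y)\big[g(\mathsf{T}x-\mathsf{T}y)-g(x-y)\big]dx\,dy .
\]
We show that this is at most $Cs^2R^{d-1}$. For the first term this follows from $\int\operatorname{div}v=0$. In the second term we replace $g$ by $\Gamma_1+\bar g$, using \eqref{newton}, and recall that $\rho_2\le C$.

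For $\Gamma_1$ we use Taylor's formula at $z=x-y$. The linear term $-s\nabla\Gamma_1(z)\cdot(v(x)-v(x-z))$ is integrable, and its integral in $x$ vanishes for each $z$. The remainder is at most $C_ds^2|z|^{2-d}$, and it vanishes unless $|z|\le2$ and $||x|-R|\le4$. It contributes at most $Cs^2R^{d-1}$.

For $\bar g$, \eqref{gb} gives
\[
\big|\bar g(\mathsf{T}x-\mathsf{T}y)-\bar g(\mathsf{T}x-y)-\bar g(x-\mathsf{T}y)+\bar g(x-y)\big|\le\frac{C_ds^2|v(x)||v(y)|}{(1+|x-y|)^d}.
\]
Since $v$ is supported in a shell of bounded width, the right side has integral at most $C_ds^2R^{d-1}$. The terms in which only one point moves add up to $\beta\int\Theta(-sv(x))\,dx$, where
\[
\Theta(a)=\int\rho_2(z)\big[\bar g(z+a)-\bar g(z)\big]dz .
\]
We have $\Theta(0)=0$ and $\Delta\Theta\le N^{-1}\int\rho_2\le1$. So the average of $\Theta$ over a centered sphere of radius $\varrho$ is at most $\varrho^2/(2d)$. When $x$ is uniform on a centered sphere, so is $v(x)$. Hence $\int\Theta(-sv)\le s^2\|v\|^2/(2d)\le C_ds^2R^{d-1}$, and the entropy bound is proved.

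If $s$ and $t$ have the same sign, Jensen's inequality gives
\[
\log\E e^{tQ}\ge t\,\E'Q-\Ent(\PP'|\PP)\ge(c_d\,st-Cs^2)R^{d-1}.
\]
Taking $s$ to be a small multiple of $t$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\E Q=0$, the lower bound follows by letting $t\to0$ in the first inequality of \eqref{mgf}.

For the upper bound put $\mathsf{s}(\xi)=N^{-2}\E|\sum_je^{i\xi\cdot x_j}|^2$. By translation invariance, $\sum_jf(x_j)$ has variance $\sum_{\xi\ne0}\mathsf{s}(\xi)|\hat f(\xi)|^2$. Proposition \ref{prop2} with $m=1$ therefore gives
\[
\sum_{\xi\ne0}\mathsf{s}(\xi)\,\frac{|\hat\eta(\xi)|^2}{|\xi|^4}\,|e^{i\xi\cdot x}-1|^2=\E\big(\bar\Phi(x)-\bar\Phi(0)\big)^2\le C\log^2(2+|x|).
\]
Note that $\hat\eta\ge\cos1$ on the unit disc. Take $x=(\ell,0)$ and $x=(0,\ell)$ with $\ell\ge1$. Also apply the variance formula to $f(x)=\eta(x)e^{i\xi_0\cdot x}$ with $\xi_0\in\mathbb{R}^2$, using \eqref{dens}. We obtain
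\[
\sum_{1/2<\ell|\xi|\le1}\mathsf{s}(\xi)\le C\ell^{-4}\log^2(2+\ell),\qquad \sum_{\xi\ne0,\ |\xi-\xi_0|\le1}\mathsf{s}(\xi)\le C .
\]
The Fourier transform of $\one_{B_R}$ has square at most $CR|\xi|^{-3}$. We sum over dyadic $\ell$ for $|\xi|\le1$, and over unit discs for $|\xi|>1$. Both series converge, and $\Var Q\le CR$.
\end{proof}

\end{document}
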